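\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cc}{\mathcal C}
\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}
\newcommand{\cm}{\mathcal M}
\newcommand{\cn}{\mathcal N}
\newcommand{\cp}{\mathcal P}
\newcommand{\cq}{\mathcal Q}
\newcommand{\cu}{\mathcal U}
\newcommand{\cw}{\mathcal W}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Menger's theorem for infinite abstract networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the infinite Menger theorem of Aharoni and Berger from digraphs to Hoffman's abstract networks. Let $\cp$ be a family, of any cardinality, of finite ordered sets, such that whenever two members cross, the beginning of either and the end of the other together contain a member. Then there are disjoint members of $\cp$, and one point on each of them, such that these points meet all members of $\cp$. More generally, Hoffman's duality theorem for supermodular weights holds in complementary slackness form for all integer weights that are bounded above. The proof does not use the theorem for infinite digraphs, and so gives a short new proof of it.
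\end{abstract}

\maketitle

\section{History of the problem}

By Menger's theorem, the largest number of disjoint $A$--$B$ paths in a finite digraph is the smallest size of a set separating $A$ from $B$. For infinite digraphs, equality of the two cardinals says little, and Erd\H{o}s proposed a structural statement in its place. The countable case was settled by Aharoni \cite{A}, and the general case by Aharoni and Berger \cite{AB}.

\begin{theorem}[Aharoni and Berger]\label{ab}
For any sets $A,B$ of vertices in a digraph, there are disjoint $A$--$B$ paths and an $A$--$B$-separating set formed by taking exactly one vertex from each of them.
\end{theorem}

Versions of this theorem have since been found for ends \cite{BDS,R}, for flows in countable networks \cite{ABGPS}, for countable digraphs with matroid constraints \cite{J1}, and for paths between many terminals \cite{J2}. In all of these the paths live in a graph. In the finite theory, Hoffman \cite{H} showed that the graph is dispensable: it is enough that one can switch from a path to another where they meet.

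By a \emph{path} we mean a non-empty finite sequence of distinct points, called \emph{vertices}. We also treat it as a set. For $v\in P$, the parts of $P$ up to $v$ and from $v$ on, both including $v$, are written $Pv$ and $vP$.

\begin{definition}
A family $\cp$ of paths on a set $V$ is an \emph{abstract network} if for all $P,Q\in\cp$ and $v\in P\cap Q$, the set $Pv\cup vQ$ contains a member of $\cp$. A set is \emph{separating} if it meets all members of $\cp$.
\end{definition}

\begin{theorem}[Hoffman]\label{hoffman}
Let $\cp$ be an abstract network on a finite set $V$, and let $c:V\to\N$. The largest number of members of $\cp$, repetitions allowed, that use each $v$ at most $c(v)$ times equals the least value of $\sum_{v\in S}c(v)$ over separating sets $S$.
\end{theorem}

See \cite{KMP,MM,M} for later work on abstract networks. As far as we know, they have been studied only on finite sets. Our first result removes this restriction.

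\begin{theorem}\label{main}
Every abstract network has a family of disjoint paths and a separating set formed by taking exactly one vertex from each path of the family.
\end{theorem}

The $A$--$B$ paths of a digraph form an abstract network, so Theorem \ref{main} contains Theorem \ref{ab}. In general, however, the path obtained by switching may skip vertices or reorder them, and one cannot pass to a digraph by joining consecutive vertices.

\begin{example}
The seven paths
\[
a_1uvb_1,\quad a_1ub_2,\quad a_2ub_2,\quad a_2b_1,\quad a_3vb_1,\quad a_3vb_3,\quad a_1b_3
\]
form an abstract network. The digraph formed by their edges has the further path $a_2uvb_3$, which contains none of them.
\end{example}

Hoffman proved his theorem with weights. Call $r:\cp\to\Z$ \emph{supermodular} if for all $P,Q\in\cp$ and $v\in P\cap Q$ there are $R,R'\in\cp$ with
\begin{equation}\label{super}
R\subseteq Pv\cup vQ,\qquad R'\subseteq Qv\cup vP,\qquad r(R)+r(R')\ge r(P)+r(Q).
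\end{equation}
For a function $y$ on vertices, let $y(P)=\sum_{v\in P}y(v)$. The following is the full form of our result. Theorem \ref{main} is its case $r\equiv1$.

\begin{theorem}\label{weighted}
Let $\cp$ be an abstract network on any set $V$, and let $r:\cp\to\Z$ be supermodular and bounded above. Then there are a family $\cm\subseteq\cp$ of disjoint paths and a function $y:V\to\N$ such that
\begin{enumerate}
\item $y(P)\ge r(P)$ for all $P\in\cp$, with equality for $P\in\cm$;
\item every vertex $v$ with $y(v)>0$ lies on a path of $\cm$.
\end{enumerate}
\end{theorem}

Neither boundedness nor integrality can be omitted, even if $y$ may take real values. To see this, give the paths $ab_n$ $(n\ge1)$ the weights $n$, or the weights $1-1/n$. For matchings in infinite graphs, a weighted theorem was proved in \cite{ABGS}. Already in digraphs, Theorem \ref{weighted} yields a simultaneous form of Theorem \ref{ab}.

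\begin{corollary}\label{chain}
Let $A_1\subseteq\dots\subseteq A_k$ and $B_1\supseteq\dots\supseteq B_k$ be sets of vertices in a digraph. There is one family of disjoint paths such that, for every $i$, some $A_i$--$B_i$-separating set consists of exactly one vertex from each $A_i$--$B_i$ path of the family.
\end{corollary}

The axiom requires a path in both $Pv\cup vQ$ and $Qv\cup vP$. We show in Section \ref{onesided} that one of the two is not enough, even if the conclusion of Theorem \ref{hoffman} is assumed for all finite parts.

Waves and hindrances, the reduction to a Hall-type statement, and the idea of popular vertices are taken from \cite{A,AB}. Section \ref{safesec} follows the plan of \cite[Section 6]{AB}. The alternating paths, ladders and half-way linkages of \cite{AB} are not used. They are replaced by a finite uncrossing argument (Lemma \ref{restore}) and by Theorem \ref{club}, which says that almost every small set can be deleted from an unhindered web without hindering it. Elementary submodels then finish the proof in the manner of \cite{S,J2}. Apart from standard set theory, the only outside result needed for Theorems \ref{main} and \ref{weighted} is Theorem \ref{hoffman}.

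\section{Notation}

\subsection{Webs}
We write $X+x$ and $X-x$ for $X\cup\{x\}$ and $X\setminus\{x\}$. Once a network $\cp$ is fixed, ``path'' means a member of $\cp$. A sequence $Pv$ is a \emph{prefix ending at $v$}, and $vP$ is a \emph{suffix from $v$}. Thus a prefix ending at $v$ and a suffix from $v$ together contain a path. A \emph{warp} is a set $\cw$ of disjoint prefixes. Its vertex set is $V[\cw]$, and its set of terminal vertices is $ter[\cw]$.

A \emph{web} $\Gamma=(V,\cp,A)$ is an abstract network with a set $A\subseteq V$ that meets each path in its initial vertex and nowhere else. The web $\Gamma-X$ consists of $V\setminus X$, the paths avoiding $X$, and $A\setminus X$. A subset of $A$ is \emph{linkable} if it is the set of initial vertices of a family of disjoint paths.

\subsection{Separation}
A set $S$ \emph{roofs} $v$ if it meets every suffix from $v$. The set of vertices roofed by $S$ is $RF(S)$. A vertex $s\in S$ is \emph{essential} in $S$ if some suffix from $s$ meets $S$ only in $s$. The essential vertices form the set $\ce(S)$.

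\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] The last vertex of $S$ on a suffix is essential in $S$. Hence $RF(\ce(S))=RF(S)$, and $\ce(S)$ is separating if $S$ is.
\item[(b)] If $S\subseteq RF(S')$ then $RF(S)\subseteq RF(S')$.
\item[(c)] If $S\subseteq S'$ then $\ce(S')\cap S\subseteq\ce(S)$. If $\ce(S')\subseteq S\subseteq S'$ then $\ce(S)=\ce(S')$.
\item[(d)] If $S$ is separating and some prefix ending at $v$ avoids $S$, then every suffix from $v$ meets $S-v$. In particular $v\in RF(S)$, and $v\notin\ce(S')$ for all $S'\supseteq S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a), (b) and the first half of (c) follow from the definitions. For the second half, take a suffix from $v\in\ce(S)$ meeting $S$ only in $v$. Its last vertex in $S'$ lies in $\ce(S')\subseteq S$, so it is $v$. In (d), the prefix and any suffix from $v$ contain a path, which must meet $S$.
\end{proof}

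Since we have no control over the order of a path obtained by switching, we shall produce prefixes by the next lemma.

\begin{lemma}\label{prefix}
Let $S$ be separating, $R$ a suffix from $s$, and $F$ a set with $R\cap S=F\cap S=\{s\}$. If $F\cup R$ contains a path, then $F$ contains a prefix ending at $s$.
\end{lemma}

\begin{proof}
A path $P\subseteq F\cup R$ meets $S$ exactly in $s$. If some $w\in Ps-s$ were on $R$, then $Pw\cup wR$ would contain a path avoiding $S$. So $Ps\subseteq F$.
\end{proof}

\section{Waves and hindrances}

\begin{definition}
A \emph{wave modulo $D$} is a warp $\cw$ avoiding $D$ such that $ter[\cw]\cup D$ is separating. This set is its \emph{front}, and the vertices of $D$ are \emph{pending}. The wave is a \emph{hindrance modulo $D$} if it misses some vertex of $A\setminus D$. We omit ``modulo $\emptyset$''. A set $X$ is \emph{safe} if there is no hindrance modulo $X$, and $\Gamma$ is \emph{unhindered} if $\emptyset$ is safe.
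\end{definition}

If $X$ is safe then $\Gamma-X$ is unhindered. The one-vertex prefixes avoiding $D$ always form a wave modulo $D$, the \emph{trivial} one. A wave with front $C$ can be \emph{trimmed} to one with front $\ce(C)$, by discarding the members ending outside $\ce(C)$ and the pending vertices outside $\ce(C)$.

\begin{lemma}\label{splice}
Let $C,C'$ be separating and let $S=\ce(C\cup C')$. Let $\cw,\cw'$ be warps whose members meet $C$, respectively $C'$, exactly in their terminal vertices. Assume that $V[\cw']\cap C\subseteq ter[\cw]$. Then $V[\cw]\cup V[\cw']$ contains a warp with terminal set $S\cap(ter[\cw]\cup ter[\cw'])$, whose members meet $S$ only in their terminal vertices, and which includes all members of $\cw$ that end in $S$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(d), $V[\cw]\subseteq RF(C)$, and no non-terminal vertex of either warp is in $S$. Let $W'\in\cw'$ end at $v\in S\setminus ter[\cw]$. Then $v\notin C$. Take a suffix $R$ from $v$ meeting $C\cup C'$ only in $v$, and a path $P\subseteq W'\cup R$. The last vertex $u$ of $P$ in $C$ lies in $W'-v$. So $u\notin S$, and $u$ is the terminal vertex of some $W\in\cw$. Put
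\[
F_v=W\cup(W'\setminus RF(C)).
\]
Then $F_v\cap S=\{v\}$. No vertex of $uP-u$ is in $RF(C)$, so $F_v\cup R$ contains $W\cup uP$, and hence a path. By Lemma \ref{prefix}, $F_v$ contains a prefix ending at $v$. Different vertices $v$ give different $W'$, $u$ and $W$. So the sets $F_v$ are disjoint from each other and from the members of $\cw$ ending in $S$.
\end{proof}

\begin{lemma}\label{limit}
Let $\mu$ be a limit ordinal, and $(B_i)_{i<\mu}$ an increasing sequence of separating sets with union $B$. Let $\cw_i$ be a wave with front $\ce(B_i)$. Suppose that every $v\in\ce(B)$ is either pending for all large $i$, or the terminal vertex of one fixed prefix in $\cw_i$ for all large $i$. Then these prefixes form a wave with front $\ce(B)$, modulo the vertices of the first kind.
\end{lemma}

\begin{proof}
Any two of these prefixes and pending vertices occur together at some stage, so they are disjoint.
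\end{proof}

By Lemma \ref{basic}(c), in such a sequence each vertex of $\ce(B)$ is in the front for all large $i$, and a vertex that leaves the front never returns.

\begin{lemma}\label{join}
For $i<\mu$, where $\mu>0$, let $\cw_i$ be a wave modulo $D_i$ with front $C_i$. Suppose that $\cw_i$ avoids $D_j$ whenever $j<i$. Then there is a wave with front $\ce(\bigcup C_i)$, modulo a subset of $\bigcup D_i$, whose vertices lie in $\bigcup V[\cw_i]$ and whose terminal vertices lie in $\bigcup ter[\cw_i]$.
\end{lemma}

\begin{proof}
We construct such a wave for every non-empty initial part of the sequence, starting by trimming $\cw_0$. At a successor step apply Lemma \ref{splice}, with the current wave as $\cw$ and the next $\cw_i$ as $\cw'$. By Lemma \ref{basic}(c) the new front is the required one. As long as a vertex stays in the front, it keeps its prefix if it has one, and otherwise remains pending. So Lemma \ref{limit} applies at limit steps.
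\end{proof}

Applying this to all waves modulo one set $D$ gives:

\begin{corollary}\label{maximal}
For every $D$ there is a wave modulo $D$ whose front roofs the fronts of all waves modulo $D$.
\end{corollary}

We call such a wave \emph{maximal}.

\section{A Hall-type formulation}

\begin{theorem}\label{hall}
If $\Gamma=(V,\cp,A)$ is unhindered, then $A$ is linkable.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{hall}]
Keep only the paths that are minimal under inclusion. They form an abstract network with the same separating sets. Let $A$ be the set of their initial vertices. If $a\in A$ lies on a path $Q$, then $aQ$ contains a path by the axiom, so $a$ is the initial vertex of $Q$. We thus have a web $\Gamma$.

Take a trimmed maximal wave $\{W_s:s\in S\}$, where $W_s$ ends at $s$. Call a path \emph{direct} if it meets $S$ exactly once. We repeatedly use the following observation.
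\begin{quote}
$(*)$ A prefix meeting $S$ only in its terminal vertex lies in $RF(S)$. A suffix meeting $S$ only in its initial vertex has no other vertex in $RF(S)$.
\end{quote}
Let $\cp'=\{sP: P\text{ is direct},\ s\in P\cap S\}$. If $sP,s'Q\in\cp'$ share a vertex $v$, then a path $R\subseteq Pv\cup vQ$ is direct and contains $s$. By $(*)$, $sR\subseteq (sP)v\cup vQ$. So $\Gamma'=(V,\cp',S)$ is a web.

A set that is separating in $\Gamma'$ is separating in $\Gamma$. Indeed, if $s$ is the last vertex of $S$ on a path $P$, then $W_s\cup sP$ contains a direct path $Q$, and $sQ\subseteq sP$ by $(*)$.

Suppose that $\Gamma'$ has a hindrance $\cu$, missing $s_0\in S$. We may assume it is trimmed. Put $S'=ter[\cu]$. Let $U\in\cu$ run from $s$ to $t$, and let $R$ be a suffix of $\Gamma'$ from $t$ meeting $S'$ only in $t$. Then $U\cup R$ contains a member of $\cp'$ starting at $s$, so $W_s\cup U\cup R$ contains a member of $\cp$. By $(*)$, $W_s-s$ avoids all members of $\cp'$. Hence Lemma \ref{prefix}, applied to $S'$ in $\Gamma$, gives a prefix ending at $t$ inside $W_s\cup U$. These prefixes are disjoint and form a wave in $\Gamma$. By maximality $S'\subseteq RF(S)$, and so $S'\subseteq S-s_0$ by $(*)$. But $S-s_0$ is not separating, since $W_{s_0}$ and a suitable suffix from $s_0$ avoid it. This is a contradiction.

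Theorem \ref{hall} now gives disjoint paths $L_s\in\cp'$, one starting at each $s\in S$. The sets $W_s\cup L_s$ are disjoint by $(*)$, and each contains a path meeting $S$ exactly in $s$.
\end{proof}

The next four sections prove Theorem \ref{hall}.

\section{Restoring deleted vertices}

\begin{lemma}\label{restore}
Let $\cw$ be a wave modulo $X$ whose terminal vertices are all essential in its front, and let $C=ter[\cw]$. Let $K$ be the set of those $x\in X$ for which some wave modulo $X-x$ has terminal set $C+x$. Then the members of $\cw$ have initial segments that form a wave modulo $K$.
\end{lemma}

\begin{proof}
Put $N=V\setminus RF(C\cup X)$. This set avoids $V[\cw]\cup X$. If $W\in\cw$ ends at $c$, choose a path $P_W$ inside the union of $W$ and a suffix from $c$ meeting $C\cup X$ only in $c$. Then $P_W$ avoids $X$, and
\[
P_Wc\subseteq W,\qquad cP_W-c\subseteq N.
\]
We must select one vertex from each $W$ so as to meet all paths avoiding $K$. By compactness it is enough to meet finitely many such paths. Enclose them in a finite set $Y$, disjoint from $K$, which contains $W\cup P_W$ whenever it meets $W$. Let $W_1,\dots,W_k$ be the members of $\cw$ inside $Y$, with terminal vertices $c_i$, and write $P_i=P_{W_i}$.

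For $Z\subseteq X\cap Y$, let $\cp_Z$ be the finite network of paths inside $(Y\setminus X)\cup Z$. A \emph{$Z$-cut} is a subset of $Y\setminus N$ meeting all these paths. Let $\tau(Z)$ be the least size of a $Z$-cut. The sets $P_i\setminus N\subseteq W_i$ are disjoint, so $\tau(Z)\ge k$. Also $\tau(\emptyset)=k$, as $\{c_1,\dots,c_k\}$ shows. If $\tau(X\cap Y)=k$, a smallest cut gives the desired selection.

Otherwise take $Z$ minimal with $\tau(Z)>k$. Adding $z\in Z$ to a smallest $(Z-z)$-cut gives a $Z$-cut $S_z$. So $\tau(Z)=k+1$, and $S_z$ is a smallest $Z$-cut containing $z$. Apply Theorem \ref{hoffman} to $\cp_Z$, with capacity $k+2$ on $N$ and $1$ elsewhere. We obtain $Q_0,\dots,Q_k\in\cp_Z$ that are disjoint outside $N$. Every smallest $Z$-cut consists of exactly one vertex from each $Q_j$.

Given smallest $Z$-cuts $S$ and $S'$, let $S\wedge S'$ consist of the earlier of their two vertices on each $Q_j$. This is again a $Z$-cut. Indeed, let $v$ be the first vertex of $P\in\cp_Z$ in $S\cup S'$, say $v\in S\cap Q_j$. If $v\notin S\wedge S'$, then $Pv\cup vQ_j$ avoids $S'$, although it contains a member of $\cp_Z$.

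Among the smallest $Z$-cuts that meet $Z$, choose $S=\{s_0,\dots,s_k\}$, with $s_j\in Q_j$, so as to minimize $\sum_j|Q_js_j|$. No $z\in Z$ precedes $s_j$ on $Q_j$, since $S\wedge S_z$ would then be a better choice. The paths $P_i$ avoid $X$ and require $k$ vertices of $S$. So, after renumbering the $Q_j$, we have $S\cap X=\{s_0\}$ and $S\cap P_i=\{s_i\}$ for $1\le i\le k$.

Let $L=\bigcup_j(Q_js_j-s_j)$. This set avoids $X$ and $S$. It also avoids each $s_iP_i$: if $w\in Q_js_j-s_j$ were on $s_iP_i$, then $Q_jw\cup wP_i$ would avoid $S$. In particular $L$ avoids $C$. By Lemma \ref{basic}(d) it therefore avoids $N$. It follows that the sets
\[
F_0=Q_0s_0,\qquad F_i=Q_is_i\cup(s_iP_i)c_i\quad(1\le i\le k)
\]
are pairwise disjoint. For $i\ge1$ we have $F_i\cap(C\cup X)=\{c_i\}$, and $F_i\cup c_iP_i=Q_is_i\cup s_iP_i$ contains a path. By Lemma \ref{prefix}, $F_i$ contains a prefix ending at $c_i$. These prefixes, together with $F_0$ and the members of $\cw$ outside $Y$, form a wave modulo $X-s_0$ with terminal set $C+s_0$. So $s_0\in K\cap Y$, a contradiction.
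\end{proof}

Say that $x\in X$ is \emph{captured at $X$} if it is a terminal vertex of some wave modulo $X-x$.

\begin{corollary}\label{capture}
\begin{enumerate}
\item[(a)] Any wave modulo $X$ can be turned, by discarding and shortening members, into a wave modulo the set of vertices captured at $X$.
\item[(b)] If $X$ is safe and $\cw$ is a hindrance modulo $X+z$, then some wave modulo $X$ has $z$ as a terminal vertex and has a front roofing $ter[\cw]$.
\end{enumerate}
\end{corollary}

\begin{proof}
Discard the members with inessential terminal vertices and apply the lemma. This gives (a). In (b) we must have $z\in K$, since otherwise the shortened wave would be a hindrance modulo $X$. The wave witnessing $z\in K$ is as required.
\end{proof}

\section{Safely linking one vertex}\label{safesec}

\begin{theorem}\label{safelink}
In an unhindered web, every $a\in A$ is the initial vertex of a safe path.
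\end{theorem}

\begin{proof}
Since the trivial wave is not a hindrance, $(a)$ is a prefix. Adding it to a hindrance modulo $\{a\}$ would give a hindrance, so $\{a\}$ is safe. By Zorn's lemma there is a maximal set $T\ni a$ with the following two properties: $T$ is a union of prefixes starting at $a$, and every finite $F$ with $a\in F\subseteq T$ is safe. Call these sets $F$ \emph{admissible}. Note that $T\cap A=\{a\}$. If $T$ contains a path we are done, so suppose it does not.

For admissible $F$, let $\cw_F$ be a maximal wave modulo $F$, with front $C_F$. Let $Y$ be the set of vertices $y\notin T$ that end a prefix starting at $a$ and contained in $T+y$. Then $Y\ne\emptyset$. By the maximality of $T$, for each $y\in Y$ there is an admissible $F_y$ such that $F_y+y$ is not safe. Corollary \ref{capture}(b) gives $y\in RF(C_{F_y})$.

\begin{assertion}\label{monotone}
No $\cw_F$ has a terminal vertex in $T$. If $F\subseteq F'$ are admissible, then $C_F\subseteq RF(C_{F'})$.
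\end{assertion}

If a member of $\cw_F$ ended at $t\in T$, discarding it would give a hindrance modulo the admissible set $F+t$. For the second statement we may assume that $F'=F+t$. If $\cw_F$ avoids $t$, it is a wave modulo $F'$ and we are done. Otherwise $t$ lies on some $W\in\cw_F$, which ends at a vertex $z\notin T$. The initial vertex of $W$ is not in $F'+z$, so $\cw_F-W$ is a hindrance modulo $F'+z$. By Corollary \ref{capture}(b), the front of some wave modulo $F'$ roofs $C_F$. This proves the assertion.

Call $t\in T$ \emph{bounded} if there is a countable family $\cf_t$ of admissible sets such that every suffix from $t$ meets $\bigcup_{F\in\cf_t}C_F$ in a vertex other than $t$. Let $T^*$ be the set of unbounded vertices of $T$. Every $\cw_F$ avoids $T^*$: its terminal vertices are outside $T$, and its other vertices in $T$ are bounded by Lemma \ref{basic}(d).

Fix $y\in Y$. Choose a countable set $X$ with $F_y\subseteq X\subseteq T$ that contains $\bigcup\cf_t$ for each bounded $t\in X$. Write $X$ as the union of admissible sets $F_y=F_0\subseteq F_1\subseteq\cdots$, and put $B=\bigcup_nC_{F_n}$. By Assertion \ref{monotone}, $B$ roofs $C_F$ for all admissible $F\subseteq X$. Hence no bounded vertex of $X$ is in $\ce(B)$. Apply Lemma \ref{join} to the waves $\cw_{F_n}$. The pending vertices of the resulting wave lie in $X\cap\ce(B)\subseteq T^*$. So we obtain a wave modulo $T^*$ which avoids $a$, has no terminal vertex in $T$, and whose front roofs $y$. A second application of Lemma \ref{join}, over all $y\in Y$, gives such a wave $\cu$ whose front roofs $Y$.

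We claim that $ter[\cu]$ is separating. If not, choose a path $P$ avoiding it, with $|P\setminus T|$ least. Then $P$ meets $T^*$. Let $t$ be its last vertex in $T$. There is a prefix ending at $t$ inside $T$, so $T\cup tP$ contains a path. That path also avoids $ter[\cu]$, so the choice of $P$ gives $Pt\subseteq T$. Thus $P$ starts at $a$, and $t$ has a successor $y$ on $P$, which belongs to $Y$. The suffix $yP$ avoids $T^*\cup ter[\cu]$, contradicting the fact that this set roofs $Y$.

So $\cu$ is a hindrance missing $a$, contrary to the hypothesis.
\end{proof}

\section{Popular vertices and safe sets}

\subsection{Stationary sets}
Let $\kappa$ be a regular uncountable cardinal. A subfamily of $[V]^{<\kappa}$ is a \emph{club} if it is cofinal under inclusion and closed under unions of chains of length less than $\kappa$. A family is \emph{stationary} if it meets every club. We use the standard facts \cite[Chapter 8]{Je} that two clubs intersect in a club, and that for clubs $\cc_x$ $(x\in V)$ the diagonal intersection $\{X: X\in\cc_x\text{ for all }x\in X\}$ is a club.

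\subsection{Almost all small sets are safe}

\begin{theorem}\label{club}
If $\Gamma$ is unhindered, then the safe sets contain a club in $[V]^{<\kappa}$.
\end{theorem}

\begin{proof}
Call $x$ \emph{popular} if the sets $X\in[V]^{<\kappa}$ at which it is captured form a stationary family. By diagonal intersection there is a club $\cc$ such that every vertex captured at a member of $\cc$ is popular. Suppose that some $X\in\cc$ is not safe. Corollary \ref{capture}(a) gives a wave modulo a set of popular vertices of $X$, which misses some $a\in A\setminus X$. We shall remove the pending vertices one by one, and obtain a hindrance.

For $i\le\kappa$ we construct increasing separating sets $B_i$, and waves $\cw_i$ modulo $D_i$ with front $\ce(B_i)$. For $i<\kappa$ we also construct increasing sets $X_i\in[V]^{<\kappa}$. We maintain that $\cw_i$ avoids $a$, and that $D_i$ is a set of popular vertices contained in $X_i$. Let $B_0$ be the front of the wave above, let $\cw_0$ be the result of trimming it, and let $X_0=X+a$. Every suffix from $a$ is a path, so it meets $B_0$, while $a\notin B_0$. Hence $a$ will never be in the front.

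\smallskip
\emph{Successor steps.} The set $D_i$ is non-empty, since otherwise $\cw_i$ would be a hindrance. Choose $x_i\in D_i$ that first became pending at as early a stage as possible. As $x_i$ is popular, it is captured at some $X'\in\cc$ which contains $X_i$ and contains each member of $\cw_i$ that it meets. Let $K$ be the set of vertices captured at $X'$. They are all popular.

Take a wave modulo $X'-x_i$ with a member $F$ ending at $x_i$. Its other members form a wave modulo $X'$. Turn this into a wave modulo $K$ by Corollary \ref{capture}(a), and put $F$ back. The result is a wave $\cw'$ modulo $K-x_i$ that avoids $X'-x_i$. Let $C'$ be its front, and let $B_{i+1}=B_i\cup C'$.

Let $Y_i$ be the vertex set of the component containing $F$ in the hypergraph $\cw_i\cup\cw'$. It is countable, since edges are finite and each vertex is in at most two of them. A member of $\cw_i$ that meets $X'$ lies in $X'-x_i$, and so forms a component by itself. Therefore
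\begin{equation}\label{onlyx}
Y_i\cap X'=\{x_i\},
\end{equation}
and the members of $\cw_i$ inside $Y_i$ avoid $X'$.

We apply Lemma \ref{splice} twice, to the fronts $\ce(B_i)$ and $C'$. Outside $Y_i$, we apply it to the members of $\cw_i$ and $\cw'$ lying there, in this order. This is allowed because those members of $\cw'$ avoid $X'\supseteq D_i$. Inside $Y_i$, we apply it with the two roles exchanged. This is allowed because the members of $\cw_i$ there avoid $X'\supseteq K$. The two resulting warps form a wave $\cw_{i+1}$ with front $\ce(B_{i+1})$ and terminal set $\ce(B_{i+1})\cap(ter[\cw_i]\cup ter[\cw'])$. In particular
\[
D_{i+1}\subseteq(D_i\cup K)-x_i .
\]
Both $\cw_i$ and $\cw'$ avoid $a$, so $\cw_{i+1}$ does too. Put $X_{i+1}=X'\cup Y_i$.

\smallskip
\emph{Limit steps.} Take unions of the sets $B_i$ and of the sets $X_i$. A terminal vertex $v$ remains terminal as long as it is in the front, and its prefix changes at step $i$ only if $v\in Y_i$. In that case $v\in X_j$ for all $j>i$. By \eqref{onlyx}, $v\in Y_j$ would then force $v=x_j$, which is pending. So the prefix of $v$ changes at most once, and Lemma \ref{limit} defines the limit wave.

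\smallskip
After step $i$ the vertex $x_i$ is never pending again, so the $x_i$ are distinct. Suppose that some vertex is pending at all stages from $i$ on. Then each $x_j$ with $i\le j<\kappa$ first became pending by stage $i$, and so lies in $X_i$. This contradicts $|X_i|<\kappa$. Hence $D_\kappa=\emptyset$, and $\cw_\kappa$ is a hindrance, which is impossible.
\end{proof}

\section{Proof of the linkability theorem}

Fix a web and a sufficiently large regular cardinal $\theta$. A \emph{model} is an elementary submodel of $H(\theta)$. In this section $\Gamma=(V,\cp,A)$ ranges over the webs obtained from the fixed one by deleting vertices, and $\lambda$ over the infinite cardinals up to the size of the fixed vertex set (or $\aleph_0$, if that set is finite).

\begin{lemma}\label{model}
Let $\Gamma$ be unhindered and $\kappa$ regular and uncountable. If $M$ is a model such that $\Gamma,\kappa\in M$, $|M|<\kappa$ and $M\cap\kappa$ is an ordinal, then $V\cap M$ is safe.
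\end{lemma}

\begin{proof}
Some club $\cc$ as in Theorem \ref{club} belongs to $M$. Then $\cc\cap M$ is a directed family of fewer than $\kappa$ subsets of $M$, with union $V\cap M$. Clubs are closed under such unions.
\end{proof}

In particular, $V\cap M$ is safe if $\Gamma\in M$, $|M|=\nu$ and $\nu+1\subseteq M$: take $\kappa=\nu^+$. Theorem \ref{hall} is the case $Z=V$ of the next lemma.

\begin{lemma}
Let $\Gamma$ be unhindered, and let $Z\subseteq H(\theta)$ have size at most $\lambda$. There is a model $M\supseteq Z\cup\{\Gamma\}\cup(\lambda+1)$ of size $\lambda$ such that $A\cap M$ is linkable by paths contained in $M$.
\end{lemma}

\begin{proof}
We use induction on $\lambda$. For $\lambda=\aleph_0$, any countable model containing $Z\cup\{\Gamma\}$ will do. Enumerate $A\cap M$ as $a_0,a_1,\dots$. By Theorem \ref{safelink} and elementarity, we can successively choose paths $P_n\in M$ such that $P_n$ starts at $a_n$ and is a safe path of $\Gamma-\bigcup_{m<n}P_m$.

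Let $\lambda$ be uncountable. We build a continuous increasing chain of models $M_i$ $(i<\operatorname{cf}\lambda)$, each of size less than $\lambda$, such that $V\cap M_i$ is safe in $\Gamma$. We obtain $M_0$, with $\lambda\in M_0$, from the induction hypothesis for $\Gamma$. We obtain $M_{i+1}\supseteq M_i$ from the induction hypothesis for the unhindered web $\Gamma-(V\cap M_i)$. Along the way we include all elements of $Z\cup\lambda$. At these stages $V\cap M_i$ is safe by the remark after Lemma \ref{model}.

It remains to ensure safety at limit stages. If $\lambda$ is regular, include all ordinals below $\sup(M_i\cap\lambda)$ in $M_{i+1}$. At a limit stage $M_i\cap\lambda$ is then an ordinal, and Lemma \ref{model} applies with $\kappa=\lambda$. If $\lambda$ is singular, fix a continuous increasing sequence of cardinals $\nu_i\ge\operatorname{cf}\lambda$ with supremum $\lambda$. Put all $\nu_i$ into $M_0$, and use the induction hypothesis for $\nu_i$ when choosing $M_i$. At a limit stage we then have $|M_i|=\nu_i$ and $\nu_i+1\subseteq M_i$, so the remark applies again.

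Now $A\cap M_0$ is linkable inside $M_0$, and $A\cap(M_{i+1}\setminus M_i)$ is linkable inside $M_{i+1}\setminus M_i$. So $M=\bigcup M_i$ is as required.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Weighted paths}

We prove Theorem \ref{weighted} by the primal--dual method, raising all weights by one at each step. For finite abstract networks this method appears in \cite{MM}. Each step will be one application of Theorem \ref{main} to an auxiliary network.

\subsection{Keeping prescribed ends}
The following lemma adapts Pym's linkage theorem \cite{P} and an argument of Diestel and Thomassen \cite{DT}.

\begin{lemma}\label{pym}
In an abstract network, let $I$ be a set of vertices that occur only as initial vertices, and $J$ a set of vertices that occur only as terminal vertices. Suppose that each set $Pv\cup vQ$ contains a path that includes all its vertices from $I\cup J$. If some family $\cn$ of disjoint paths covers $I\cup J$, then the family in Theorem \ref{main} can be chosen to cover $I\cup J$.
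\end{lemma}

\begin{proof}
Let $\cq$ and $S$ be given by Theorem \ref{main}. For a path $P$, let $\hat P$ be its prefix up to its first vertex in $S$. Consider choices of a \emph{pointer} $p_N\in\hat N$ for every $N\in\cn$ with the following property: if a vertex $w$ of some $Np_N-p_N$ lies on $\hat Q$, where $Q\in\cq$, then some pointer lies on $\hat Q$ after $w$. The initial vertices are such a choice. Each $\hat Q$ meets only finitely many members of $\cn$, so Zorn's lemma gives a choice that is maximal in the pointwise order. In it, every pointer lies on some $\hat Q$ and is the last pointer there. Otherwise it would not be the terminal vertex of $\hat N$, and could be advanced by one step.

Let $Q\in\cq$ contain $s\in S$. Put $L_s=Np_N\cup p_N\hat Q$ if $\hat Q$ carries the pointer $p_N$, and $L_s=\hat Q$ if it carries none. These sets are pairwise disjoint. In the first case, let $P_s\subseteq Np_N\cup p_NQ$ be a path as in the hypothesis. In the second, let $P_s=Q$. Then $P_s\cap S=\{s\}$, and $P_ss\subseteq L_s$, as in Lemma \ref{prefix}. Every vertex of $I$ is the initial vertex of some $P_s$.

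Reversing all paths, we similarly obtain disjoint sets $L'_s$ and paths $P'_s$ with $sP'_s\subseteq L'_s$, such that every vertex of $J$ is the terminal vertex of some $P'_s$. Each vertex of $L_s-s$ ends a prefix avoiding $S$, and each vertex of $L'_t-t$ starts a suffix avoiding $S$. No vertex does both, so the sets $L_s\cup L'_s$ are pairwise disjoint. The hypothesis, applied to $P_ss\cup sP'_s$, gives the required paths.
\end{proof}

\subsection{Proof of Theorem \ref{weighted}}
Call $(\cm,y)$ a \emph{solution} for $r$ if it satisfies the theorem. If $r\le0$, then $(\emptyset,0)$ is a solution. Adding a constant preserves supermodularity. So it suffices to turn a solution $(\cm,y)$ for $r$ into a solution for $r+1$.

Let $Z=\{v:y(v)>0\}$ and $\sigma(P)=y(P)-r(P)$. Call $P$ \emph{tight} if $\sigma(P)=0$. For $R,R'$ as in \eqref{super}, the indicator functions satisfy
\begin{equation}\label{chi}
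\chi_R\le\chi_{Pv}+\chi_{vQ}-\chi_v,\qquad \chi_{R'}\le\chi_{Qv}+\chi_{vP}-\chi_v .
\end{equation}
The right-hand sides add up to $\chi_P+\chi_Q$. Hence
\begin{equation}\label{slack}
\sigma(R)+\sigma(R')\le\sigma(P)+\sigma(Q),
\end{equation}
and equality here forces equality in \eqref{chi} at every vertex of $Z$. In particular, if $P$ and $Q$ are tight, then $R$ is tight, $R\cap Z=(Pv\cup vQ)\cap Z$, and $Pv\cap vQ\cap Z\subseteq\{v\}$. The last fact gives:
\begin{quote}
(O) Two vertices, at least one of which is in $Z$, appear in the same order on all tight paths containing both.
\end{quote}

Split every $z\in Z$ into two \emph{marked} vertices $z^-$ and $z^+$. Cut each tight path at its vertices in $Z$ into \emph{pieces}, so that the piece before $z$ ends with $z^-$ and the piece after $z$ starts with $z^+$. A path with $q$ vertices in $Z$ has $q+1$ pieces. A piece is \emph{lean} if it properly contains no piece with the same marked vertices. By (O) we can glue tight paths:
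\begin{quote}
(G) Let $P,Q$ be tight and $z\in P\cap Q\cap Z$. There is a tight path whose pieces correspond, in order, to those of $P$ up to $z^-$ followed by those of $Q$ from $z^+$. Each is contained in the corresponding piece and has the same marked vertices.
\end{quote}

\begin{assertion}
The lean pieces form an abstract network that satisfies the hypotheses of Lemma \ref{pym}, with $I=\{z^+:z\in Z\}$ and $J=\{z^-:z\in Z\}$.
\end{assertion}

\begin{proof}
For $\cn$, take the pieces of the paths of $\cm$, and shrink each to a lean piece with the same marked vertices.

Let $\alpha$ and $\beta$ be lean pieces of tight paths $P$ and $Q$, with a common vertex $v$. If $v$ is marked, then $\alpha v\cup v\beta$ is $\alpha$ or $\beta$. Otherwise take $R$ as in \eqref{super}. Let $z$ be the last vertex of $Z$ on $Pv$, and $z'$ the first on $vQ$, as far as they exist.

Suppose that both exist and that $z'$ precedes $z$ on $R$. Glue $R$ and $P$ at $z$ by (G). Since $\alpha$ is lean, the piece of the new path that starts at $z^+$ has the same vertices as $\alpha$. So $z'$ precedes $v$ on the new path, although it follows $v$ on $Q$. This contradicts (O).

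It now follows from (O) that $R$ has a piece running from $z^+$ to $z'^-$. (It runs from the start of $R$ if $z$ does not exist, and to the end of $R$ if $z'$ does not exist.) By (O) again, its unmarked vertices lie in neither $Pz$ nor $z'Q$. So it is contained in $\alpha v\cup v\beta$, and we shrink it to a lean piece with the same marked vertices.
\end{proof}

We obtain a family $\cq$ of disjoint lean pieces covering all marked vertices, and a set $S$, consisting of one vertex from each of them, that meets all pieces. Call two members of $\cq$ consecutive if the first ends with some $z^-$ and the second starts with $z^+$. By (G) and leanness, any $m+1$ consecutive members are, as sets, successive pieces of a tight path $P$. Then $m\le y(P)=r(P)$. Since $r$ is bounded above, $\cq$ splits into finite maximal sequences of consecutive members, and each sequence consists of all pieces of a tight path. These tight paths form a disjoint family $\cm'$ covering $Z$ and the unmarked vertices of $S$.

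Define
\[
\delta(v)=\chi_S(v)\quad(v\notin Z),\qquad \delta(z)=\chi_S(z^-)+\chi_S(z^+)-1\quad(z\in Z),
\]
and put $y'=y+\delta$. Then $y'\ge0$, and $y'$ vanishes outside the paths of $\cm'$. Counting pieces gives $\delta(P)\ge1$ for every tight $P$. For $T\in\cm'$ and $z\in T\cap Z$ it gives
\[
\delta(T)=1,\qquad\delta(Tz)=\chi_S(z^+)\ge0,\qquad\delta(zT)=\chi_S(z^-)\ge0 .
\]
So $\sigma'=y'-r-1$ vanishes on $\cm'$. It remains to prove that $\sigma'(P)\ge0$ for all $P$. We use induction on $\sigma(P)$, the tight case being known.

Let $\sigma(P)\ge1$. For $z\in P\cap Z$, take the path $T\in\cm'$ through $z$, and paths $R\subseteq Pz\cup zT$ and $R'\subseteq Tz\cup zP$ as in \eqref{super}. Inequality \eqref{slack} holds for $\sigma'$ too, so
\[
\sigma(R)+\sigma(R')\le\sigma(P),\qquad\sigma'(R)+\sigma'(R')\le\sigma'(P).
\]
If for some $z$ both $\sigma(R)$ and $\sigma(R')$ are less than $\sigma(P)$, we are done by induction. Otherwise, for each $z$, one of $R,R'$ is tight and \eqref{chi} holds with equality on $Z$. If $R$ is tight then, since $\delta\ge0$ outside $Z$,
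\[
1\le\delta(R)\le\delta(Pz)+\delta(zT)-\delta(z)=\delta(Pz)+1-\delta(Tz),
\]
so $\delta(Pz)\ge0$. If $R'$ is tight, then similarly $\delta(zP)\ge0$.

Take the last $z\in P\cap Z$ with $\delta(Pz)\ge0$, and the next vertex $z'$ of $P\cap Z$, which satisfies $\delta(z'P)\ge0$. (If there is no such $z$, let $z'$ be the first vertex of $P\cap Z$; if there is no $z'$, omit it.) The rest of $P$ avoids $Z$, so $\delta(P)\ge0$. Hence $\sigma'(P)=\sigma(P)+\delta(P)-1\ge0$. Thus $(\cm',y')$ is a solution for $r+1$. \qed

\begin{remark}
Arbitrary cardinal capacities $c(v)\ge1$ are included. Replace $v$ by $c(v)$ copies, apply the theorem, and let $y(v)$ be the least value on a copy of $v$. Every $v$ is then used at most $c(v)$ times, and exactly $c(v)$ times if $y(v)>0$.
\end{remark}

\subsection{Proof of Corollary \ref{chain}}
For $a\in A_k$ let $f(a)$ be the least $i$ with $a\in A_i$. For $b\in B_1$ let $g(b)$ be the largest $i$ with $b\in B_i$. Give a directed path from $a$ to $b$ the weight $g(b)-f(a)+1$. This is supermodular, since every walk contains a path with the same ends. Let $(\cm,y)$ be a solution.

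Let $\pi(v)$ be the least value of $f(a)+y(W-v)$ over directed paths $W$ from a vertex $a\in A_k$ to $v$, or $\infty$ if there is none. Put
\[
S_i=\{v:\pi(v)\le i<\pi(v)+y(v)\}.
\]
We have $\pi(v)\le\pi(u)+y(u)$ for each edge $uv$, as well as $\pi(a)\le f(a)$ and $\pi(b)+y(b)\ge g(b)+1$. So $S_i$ meets every $A_i$--$B_i$ path.

If $P\in\cm$ runs from $a$ to $b$, tightness forces equality in all these inequalities along $P$. So $P$ has exactly one vertex in $S_i$ if $f(a)\le i\le g(b)$, and none otherwise. Finally, $y$ is positive on $S_i$, so $S_i$ is covered by $\cm$. \qed

\section{Switching in one direction}\label{onesided}

One might hope to deduce Theorem \ref{main} from the finite theorem by a general transfer principle, such as \cite[Conjecture 6.3]{GH}. The next example shows that this fails even in the presence of half of Hoffman's axiom.

\begin{theorem}
There is a countable family $\cp$ of paths such that:
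\begin{enumerate}
\item for $P,Q\in\cp$ and $v\in P\cap Q$, at least one of $Pv\cup vQ$ and $Qv\cup vP$ contains a member of $\cp$;
\item the members of $\cp$ inside any finite set of vertices satisfy the conclusion of Theorem \ref{hoffman};
\item $\cp$ does not satisfy the conclusion of Theorem \ref{main}.
\end{enumerate}
\end{theorem}

\begin{proof}
Let the vertices of an auxiliary family $\mathcal H$ be the intervals $[n,k]$ of positive integers, where $n\le k$. Its paths are the sequences
\[
([n,k],[n+1,k_{n+1}],\dots,[k,k_k])\qquad\text{with all }k_m\ge k .
\]
Call $[n,k]$ the \emph{head} of such a path. List the intervals as $I_0,I_1,\dots$ by increasing right end, and by increasing left end in case of ties. In this list the head of a path precedes its other vertices. Obtain $\cp$ by replacing $I_t$ with $2^t$ copies, any one of which may be used in its place.

(1) Suppose that the head of $P$ has right end $k$, no larger than that of the head of $Q$. Then $Pv$, continued along $Q$ up to the interval with left end $k$, is a path.

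(2) Adding up the capacities of copies, it suffices to treat $\mathcal H$ on the subintervals of some $[1,K]$, with capacities $c$. Consider integers $0\le h(I)\le c(I)$ such that
\begin{equation}\label{system}
\sum_{I\supseteq[m,j]}h(I)\le\sum_{k\ge j}c([m,k])\qquad\text{for all }[m,j]\subseteq[1,K].
\end{equation}
There is then a packing with $h(I)$ paths headed by each $I$. Indeed, for each $m$, the heads $[n,k]$ with $n<m\le k$ must be supplied with intervals $[m,k']$, $k'\ge k$, from the remaining capacity $c-h$, and \eqref{system} is Hall's condition for this.

The matrix of \eqref{system}, together with the unit rows $h(I)\le c(I)$, is balanced. For, in a cycle submatrix, take the column $I$ with least right end, and its two rows $J,J'$ with $\min J\le\min J'$. The other column containing $J$ contains $J'$ as well, so the submatrix has order two.

For a balanced matrix $M$ and a non-negative integer vector $b$, the program $\max\{\mathbf 1h:Mh\le b,\ h\ge0\}$ and its dual have integer optima \cite{FHO}. So some set of rows meets all columns and has right-hand sides summing to $\max\sum_Ih(I)$. Select the intervals $[m,k]$, $k\ge j$, for each such row $[m,j]$, and the interval $I$ for each such unit row. The selected intervals meet every path, since its head is a column. Their capacity is at most the size of the packing, which proves (2).

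(3) Suppose that $\cq$ and $S$ are as in Theorem \ref{main}. Let $C$ be the set of intervals all of whose copies are in $S$. We claim that $I\in C$ if and only if $I$ heads a path of $\mathcal H$ whose other vertices are outside $C$. One direction holds because $C$ meets all paths of $\mathcal H$. Conversely, let $I_t\in C$. Its $2^t$ copies lie on distinct members of $\cq$, and at most $2^t-1$ of these contain a copy of an earlier interval. So one of them has head $I_t$, and its other vertices are outside $S$.

Call $m$ \emph{heavy} if $[m,k]\in C$ for all large $k$. By the claim, $m$ is heavy if and only if no larger number is heavy. This is Yablo's paradox \cite{Y}. If $m$ is heavy, then $m+1$ is both heavy and not heavy, while if no number is heavy, then all are.
\end{proof}

\section{Open problems}

The star example after Theorem \ref{weighted} has unbounded weights at a single vertex. Our proof needs a global bound, since it starts from $r-\sup r$. We have not been able to close this gap.

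\begin{problem}
Does Theorem \ref{weighted} hold if, for each vertex $v$, the weights of the paths through $v$ are bounded above?
\end{problem}

Abstract networks do not exhaust the classical families that satisfy the conclusion of Theorem \ref{hoffman}. Directed cuts are another such family \cite{GH}.

\begin{problem}
Is there a condition on hypergraphs with finite edges that implies the conclusion of Theorem \ref{main}, and holds both for abstract networks and for the finite directed cuts of a digraph?
\end{problem}

\end{document}
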